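\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\Kh}{\widehat K}
\newcommand{\Hh}{\widehat H}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\MK}{MK}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
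\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[RRG for higher $K$-groups]{Coherent sheaves, nodal curves, and RRG for higher $K$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Riemann-Roch-Grothendieck theorem for all the Quillen $K$-groups of coherent sheaves and all holomorphic maps of compact complex manifolds. It holds without denominators in multiplicative $K$-theory, and with the denominators of Pappas in integral Deligne cohomology. For $K_0$ and real coefficients, it is the theorem of Bismut, Shen and Wei.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

For a compact complex manifold $X$ and $i\ge0$, let $K_i(X)$ be the Quillen $K$-group of the category of coherent $\cO_X$-modules. It is also the $K$-group of the category $\Perf(X)$ of perfect complexes \cite{Bar}. So a holomorphic map $f:X\to Y$ of compact complex manifolds induces a pull-back $f^*$ and a direct image $f_!$. Bismut, Shen and Wei \cite{BSW} defined a Chern character on $K_0(X)$ with values in real Bott-Chern cohomology, and proved that
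\begin{equation}\label{eq:rrg}
\Td(TY)\ch(f_!\sigma)=f_*\left[\Td(TX)\ch(\sigma)\right].
\end{equation}
We extend this formula to every $K_i$, with integral coefficients.

Our target is Karoubi's multiplicative $K$-group $\MK^{-i}(X)$ \cite{Kar}. If $KU$ denotes topological $K$-theory, there is an exact sequence
\[
KU^{-i-1}(X)\to\bigoplus_pH^{2p-i-1}(X,\Omega_X^{<p})\to\MK^{-i}(X)\to KU^{-i}(X).
\]
Put $\T=\R/\Z$. We realize $\MK^{-i}(X)$ as a direct summand of a group $\MK(X\times\T^i)$. These groups have Gysin maps $f_!$, whose definition involves only topology and differential forms.

\begin{theorem}\label{thm:main}
For $i\ge0$, there are homomorphisms $r:K_i(X)\to\MK^{-i}(X)$ with the following properties.
\begin{enumerate}
\item They commute with pull-backs and are $K_0(X)$-linear.
\item On the $K$-groups of holomorphic vector bundles, the Chern character of $r$ is the Beilinson-Gillet regulator.
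\item For every holomorphic map $f:X\to Y$ of compact complex manifolds and every $\sigma\in K_i(X)$,
\begin{equation}\label{eq:main}
r(f_!\sigma)=f_!\,r(\sigma).
\end{equation}
\end{enumerate}
\end{theorem}

The class $r(\sigma)$ has integral Newton classes $\mathfrak s_k(\sigma)\in H^{2k-i}_{\mathcal D}(X,\Z(k))$ in Deligne cohomology, and we set $\ch(\sigma)=\sum_k\mathfrak s_k(\sigma)/k!$. Let
\[
m_p=\prod_{\ell\ \mathrm{prime}}\ell^{\lfloor p/(\ell-1)\rfloor}
\]
be the denominator of the $p$-th Todd polynomial, and let $\mathfrak t_p$ be its numerator. The numerator of the component of weight $p$ of $\Td(TX)\ch(\sigma)$ is
\begin{equation}\label{eq:Theta}
\Theta_p(\sigma)=\sum_{k=0}^p\frac{m_p}{k!\,m_{p-k}}\,\mathfrak s_k(\sigma)\,\mathfrak t_{p-k}(TX).
\end{equation}
The coefficients in this sum are integers \cite[Lemma 2.1]{Pap}.

\begin{theorem}\label{thm:int}
Assume that $X,Y$ are connected, and put $d=\dim X-\dim Y$. Let $\sigma\in K_i(X)$, $p\ge0$, and $k=\max(p,p+d)$. Then
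\begin{equation}\label{eq:int}
\frac{m_k}{m_p}\,\Theta_p(f_!\sigma)=\frac{m_k}{m_{p+d}}\,f_*\Theta_{p+d}(\sigma)\quad\text{in }H^{2p-i}_{\mathcal D}(Y,\Z(p)),
\end{equation}
the right-hand side being $0$ if $p+d<0$. In particular, \eqref{eq:rrg} holds in $\bigoplus_pH_{\mathcal D}^{2p-i}(Y,\Q(p))$ for every $i\ge0$.
\end{theorem}

The group $H^{2p}_{\mathcal D}(X,\R(p))$ is the real Bott-Chern group of bidegree $(p,p)$ \cite{Bur}. By the uniqueness statement \cite[Theorem 9.4]{BSW}, for $i=0$ our Chern character maps to the one of \cite{BSW}. So Theorem \ref{thm:int} contains \cite[Theorem 1.1]{BSW}.

As in \cite{BSW}, our manifolds are compact, and the Chern character of coherent sheaves is given by an explicit construction. We identify it with the usual regulator on classes of vector bundles, hence on all of $K_i(X)$ when $X$ is projective. For other classes, we do not compare it with the regulator that one could obtain by sheafifying $K$-theory.

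\subsection{The construction of $r$}
A rational curve $C$ with one node has $K_{-1}(C)=\Z$. Multiplying $i$ times by the generator turns $\sigma\in K_i(X)$ into the class of a perfect complex on the singular space $X\times C^i$. We resolve this complex by an antiholomorphic superconnection in the sense of Block \cite{Blo}. Its Chern character forms live on $X\times(\PP^1)^i$, and they agree on opposite faces. A residue map then carries its class to $X\times\T^i$.

\subsection{The Riemann-Roch theorem}
Using the graph of $f$, we treat embeddings and projections separately.

\subsubsection{Embeddings}
Here the deformation to the normal cone applies to all $K$-groups at once.

\subsubsection{Projections}
For $X\times S\to S$, we need an index theorem over the singular base $S\times C^i$. A cohomological formula on its normalization would lose $\sigma$, so we use transgression forms that commute with base change.

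On a non-K\"ahler manifold, the local index density of $\db+\db^*$ may diverge. We add to this operator a term of degree $-1$ that makes its torsion $3$-form closed. The new operator is not self-adjoint, but it respects the Hodge filtration and its local index density converges. No hypoelliptic Laplacian is needed. The resulting analytic index differs from the Gysin map by a term that depends only on $X$, and we compute this term on the diagonal of $X\times X$.

\subsection{Earlier work}
For $K_0$ and arbitrary holomorphic maps, the formula was proved by O'Brian, Toledo and Tong \cite{OTT} in Hodge cohomology, by Levy \cite{Levy} in topological $K$-theory, and in \cite{BSW} in Bott-Chern cohomology. Clausen and Scholze \cite{ClS} gave a new proof in Hodge cohomology. For $K_0$ and projective morphisms, Grivaux \cite{Gri} and Wu \cite{Wu} treated rational Deligne and rational Bott-Chern cohomology.

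In algebraic geometry, the theorem for higher $K$-groups is due to Gillet \cite{Gil}; see \cite{NN} for proper morphisms. Pappas \cite{Pap} proved the analogue of \eqref{eq:int} for $K_0$, in the Chow groups of quasi-projective varieties, and he suggested looking for an integral form of Gillet's theorem. We know of no earlier result in Deligne or Bott-Chern cohomology for $i>0$ and general holomorphic maps.

Many of our tools are borrowed. Superconnection resolutions and their elliptic direct images come from \cite{Blo,BSW}, and the local index theorem with closed torsion from Bismut \cite{Bis}. Representing higher $K$-classes on normal crossing varieties is an idea found in Levine \cite{Lev}. Our residue is modelled on the formulas of Burgos-Wang \cite{BW} and of Kerr, Lewis and M\"uller-Stach \cite{KLM}. The bordism definition of integration is that of Simons and Sullivan \cite{SS}. Section \ref{sec:fam} is close to the index theorem of Freed and Lott \cite{FL}; see also Berthomieu \cite{Ber} for direct images in multiplicative $K$-theory. Testing a Riemann-Roch formula on the diagonal is Kashiwara's method for Hodge cohomology \cite{Gri2}.

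\subsection{The organization of the paper}
Section \ref{sec:MK} defines $\MK$ and its Gysin maps, and Section \ref{sec:reg} constructs $r$. Embeddings are treated in Section \ref{sec:emb}. Section \ref{sec:fam} studies smooth families of Dirac operators, and Section \ref{sec:proj} applies the results to projections. In Section \ref{sec:int}, we pass to Deligne cohomology.

Throughout, forms are complex valued, and connections need not be unitary. Numbered references to \cite{BSW} follow its first arXiv version.

\section{Differential and multiplicative $K$-theory}\label{sec:MK}

This Section sets up the groups in which our formula is stated. Subsection \ref{ss:Kh} recalls differential $K$-theory, Subsection \ref{ss:intK} defines integration, and Subsection \ref{ss:Gys} introduces $\MK$ and its Gysin maps.

\subsection{Differential $K$-theory}\label{ss:Kh}
Let $Z$ be a compact manifold, possibly with corners. If $A$ is a superconnection on a $\Z_2$-graded bundle $E$, let $\ch(A)$ be the form $\Tr_{\mathrm s}[\exp(-A^2)]$, normalized by the usual powers of $2\pi\sqrt{-1}$. A path $A_s$ has a Chern-Simons form $\CS(A_s)$, whose differential is the variation of $\ch(A_s)$. Up to normalization, it is $\int\Tr_{\mathrm s}[\dot A_s\exp(-A_s^2)]ds$.

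Modulo exact forms, $\CS(A_s)$ depends only on the endpoints, and it is unchanged when $A_s$ is conjugated by a path of even automorphisms. It vanishes if $A_0$ preserves a filtration for which $A_s-A_0$ is strictly triangular.

The ring $\Kh(Z)$ is generated by classes $[E,A]$, and by classes $a(\alpha)$, where $\alpha$ is an odd form modulo exact forms \cite{Kar,FL}. These symbols are additive, reversing the grading changes the sign, and
\[
[E,A_1]-[E,A_0]=a(\CS(A_s)).
\]
The curvature is given by $R[E,A]=\ch(A)$ and $R\,a(\alpha)=d\alpha$, and we have $x\,a(\alpha)=a(R(x)\alpha)$. For $x\in\Kh(Z\times[0,1])$,
\begin{equation}\label{eq:hom}
x|_{Z\times1}-x|_{Z\times0}=a\Bigl(\int_{[0,1]}R(x)\Bigr).
\end{equation}

Let $A_{[k]}$ be the component of $A$ of form degree $k$, and put $A_T=\sum_kT^{(1-k)/2}A_{[k]}$. If $A_{[0]}$ is self-adjoint and invertible, the path $(A_T)_{T\ge1}$ has a convergent Chern-Simons form $\CS_\infty(A)$, with $d\CS_\infty(A)=-\ch(A)$ \cite[Chapter 9]{BGV}. Moreover,
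\begin{equation}\label{eq:van}
[E,A]=-a(\CS_\infty(A)).
\end{equation}
Indeed, the difference of the two sides has zero curvature, so by \eqref{eq:hom} it is invariant under deformation. We may thus take $A=\nabla+v$, with $v^2=1$ and $[\nabla,v]=0$, and then both sides vanish.

\subsection{Integration}\label{ss:intK}
Let $M$ be a closed stably complex manifold of odd dimension, with a connection on its stable tangent bundle, and let $x\in\Kh(M)$. Since $MU_{\mathrm{odd}}(BU)=0$, $M$ bounds a stably complex manifold $W$ to which $x$ extends. As in \cite{SS}, put
\[
\int^K_Mx=\int_W\Td(W)R(x)\in\C/\Z.
\]
By the integrality of indices on closed manifolds, this does not depend on $W$ or on the extensions. We have $\int^K_Ma(\alpha)=\int_M\Td(M)\alpha$.

Let $Q$ be a Hermitian bundle of rank $k$ on $M$, with a connection $\nabla$, and put $\lambda(Q)=\sum_j(-1)^j[\Lambda^jQ^*]$. Let $\mathsf s$ be a section of $Q$ transverse to zero. Its zero set $M'$ is given the stable tangent bundle $TM-Q$. Outside $M'$, set
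\[
\nabla_u=\nabla-u\,(\nabla\mathsf s)\otimes\mathsf s^*/|\mathsf s|^2,\qquad0\le u\le1.
\]
Let $\psi$ be minus the transgression of the top Chern form along this path. Then $\nabla_1\mathsf s=0$, and $\psi=O(|\mathsf s|^{1-2k})$ is integrable. Chern's residue formula \cite{HL} states that $d\psi=c_k(\nabla)-\delta_{M'}$.

\begin{lemma}\label{lem:zero}
For $x\in\Kh(M)$,
\[
\int^K_M\lambda(Q)x-\int^K_{M'}x=\int_M\psi\,\Td(M)\Td(Q)^{-1}R(x).
\]
\end{lemma}
\begin{proof}
As $MU_{\mathrm{odd}}(BU(k)\times BU)=0$, we can choose $W$ so that $Q$ and $x$ extend to $W$. Extend $\mathsf s$ transversally. Since $R(\lambda(Q))=c_k(\nabla)\Td(Q)^{-1}$, the left-hand side is $\int_Wd\psi\,\Td(W)\Td(Q)^{-1}R(x)$. We conclude by Stokes' formula.
\end{proof}

\subsection{Multiplicative $K$-theory and Gysin maps}\label{ss:Gys}
Let $P=X\times\T^i$. We give weight $1$ to the $(1,0)$-forms of $X$, and weight $-1$ to its $(0,1)$-forms and to the $1$-forms of $\T^i$. Let $\cF$ be the algebra of forms on $P$ all of whose components have weight $\ge0$, and let $\cF'$ be the corresponding space of currents. In degrees $2p$ and $2p-1$, this is the step $F^p$ of the Hodge filtration. Holomorphic direct images preserve $\cF'$. Put
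\[
\MK(P)=\{x\in\Kh(P):R(x)\in\cF\}\,/\,a(\cF^{\mathrm{odd}}).
\]
The summand $\MK^{-i}(X)$ consists of the classes that vanish on the $i$ coordinate subtori of codimension $1$.

Holomorphic bundles will carry connections compatible with their holomorphic structure. Their characteristic forms, and the transgressions between two such connections, lie in $\cF$. Circles carry the stable framing induced by the disc. We write $P^\natural=P$ if $i$ is odd, and $P^\natural=P\times\T$ if $i$ is even. Objects on $P$ are tacitly pulled back to $P^\natural$.

\begin{proposition}\label{prop:gys}
Let $f:X\to Y$ be holomorphic, and let $x\in\MK(X\times\T^i)$. There is a unique class $y=f_!x$ in $\MK(Y\times\T^i)$ with the following property. Given representatives of $x$ and $y$, there is an odd current $\eta\in\cF'$ on $Y\times\T^i$ such that for all $\xi\in\Kh((Y\times\T^i)^\natural)$,
\begin{equation}\label{eq:gys}
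\int^K_{(Y\times\T^i)^\natural}y\,\xi-\int^K_{(X\times\T^i)^\natural}x\,f^*\xi=\int\eta\,R(\xi)\quad\text{in }\C/\Z.
\end{equation}
The maps $f_!$ are additive and functorial, and
\begin{equation}\label{eq:curv}
\Td(Y)R(y)-f_*[\Td(X)R(x)]=d\eta.
\end{equation}
\end{proposition}
\begin{proof}
Put $P=Y\times\T^i$. Consider the homomorphisms $\chi:\Kh(P^\natural)\to\C/\Z$ that satisfy $\chi(a(\alpha))=\int\Xi\,\alpha$ for an even current $\Xi$ on $P$. If $i$ is even, we also require $\chi$ to vanish on $\Kh(P)$. For $y\in\Kh(P)$, the map $\chi_y(\xi)=\int^Ky\,\xi$ is of this kind, with $\Xi=\Td(Y)R(y)$. So is the map $\xi\mapsto\int\eta R(\xi)$, with $\Xi=d\eta$.

The duality theorem of differential $K$-theory \cite{FMS,SS} says that $y\mapsto\chi_y$ is a bijection onto the $\chi$ whose current $\Xi$ is smooth. On curvatures and on flat classes, this is Poincar\'e duality for $KU^*(P)$ and $KU^*(P;\C/\Z)$. Recall also that by Dolbeault's lemma, the inclusion of forms into currents is a quasi-isomorphism on each $F^p$.

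The homomorphism $\chi_x\circ f^*$ has $\Xi=f_*[\Td(X)R(x)]\in\cF'$. Choose $\eta\in\cF'$ such that $\Xi+d\eta$ is smooth. Duality then gives $y$, and \eqref{eq:curv} holds.

For uniqueness, assume that $\chi_y(\xi)=\int\eta R(\xi)$, with $\eta\in\cF'$. Then $d\eta$ is smooth, so $\eta$ is the sum of an exact current and of a form $\eta_0\in\cF$. Hence $y=a(\Td(Y)^{-1}\eta_0)$ vanishes in $\MK(P)$.

A change of representatives or of connections modifies $\eta$ by an element of $\cF'$. Functoriality follows by adding two identities \eqref{eq:gys}.
\end{proof}

\begin{proposition}\label{prop:zero}
Let $W$ be a compact complex manifold, and let $j:X\to W$ be the zero set of a holomorphic section of a bundle $Q$, transverse to zero. Then $j_!j^*x=\lambda(Q)x$ for all $x\in\MK(W\times\T^i)$.
\end{proposition}
\begin{proof}
The form $\nabla\mathsf s$ has type $(1,0)$, so the connections $\nabla_u$ are compatible with the holomorphic structure, and $\psi\in\cF'$. Since $0\to TX\to TW|_X\to Q|_X\to0$ is a holomorphic exact sequence, the transgression from $\Td(TW-Q)$ to $\Td(X)$ lies in $\cF$. So Lemma \ref{lem:zero}, applied to $x\xi$, gives \eqref{eq:gys}.
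\end{proof}

\section{The regulator on higher $K$-groups}\label{sec:reg}

We now construct $r$. Subsection \ref{ss:nodal} introduces the nodal curve and the residue map. In Subsection \ref{ss:models}, we resolve perfect complexes on $X\times C^i$ by superconnections. Their classes in $\MK$, and then $r$, are defined in Subsection \ref{ss:class}.

\subsection{The nodal curve and the residue}\label{ss:nodal}
Let $C$ be obtained from $\PP^1$ by identifying $0$ and $\infty$. It is resolved by the semi-simplicial manifold $C_\bullet=(\mathrm{pt}\rightrightarrows\PP^1)$. The group $\pi_{-1}\operatorname{holim}K(C_\bullet)$ is infinite cyclic, generated by the boundary $\varepsilon$ of $1\in K_0(\mathrm{pt})$. By Bass's Mayer-Vietoris sequence for the normalization \cite[\S III.4]{Wei}, $K_{-1}(C)$ maps isomorphically to this group. Let $e\in K_{-1}(C)$ be the preimage of $\varepsilon$.

Put $V=X\times C^i$. The external product in nonconnective $K$-theory \cite{BGT} gives a homomorphism
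\[
K_i(X)\to K_0(\Perf(V)),\qquad\sigma\mapsto\langle\sigma\rangle=\sigma\times e\times\dots\times e.
\]
It is $K_0(X)$-linear and commutes with pull-backs. By flat base change and the projection formula, it also commutes with direct images.

By a form on $V$, we mean a smooth form on $X\times(\PP^1)^i$ whose pull-backs to the faces $z_j=0$ and $z_j=\infty$ agree, for every $j$. A smooth bundle on $V$ is the image of a projector whose entries are such functions. Its superconnections are required to agree on opposite faces. We define $\cF$, $\Kh(V)$ and $\MK(V)$ as before, now giving weight $1$ to $dz_j$ and weight $-1$ to $d\overline z_j$. Equations \eqref{eq:hom} and \eqref{eq:van} remain valid, with the same proofs.

Let $g:\T\to C$ be a smooth loop that runs along the positive real axis from $0$ to $\infty$, and is constant near $0\in\T$. Let $\ell=-\log z/2\pi\sqrt{-1}$, with the cut along this axis. If $u,\alpha,\beta$ are forms of degree $0,1,2$ on $C$, define forms on $\T$ by
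\begin{align*}
\rho u&=u(0),&\rho\alpha&=\Bigl(\int_{\PP^1}d\ell\wedge\alpha\Bigr)ds,&\rho\beta&=0,\\
hu&=0,&h\alpha(s)&=\int_0^sg^*\alpha-s\int_\T g^*\alpha,&h\beta&=\Bigl(\int_{\PP^1}\ell\beta\Bigr)ds.
\end{align*}
Stokes' formula on the slit sphere reads $\int d\ell\wedge\alpha+\int\ell\,d\alpha=\int_\T g^*\alpha$. It follows that
\begin{equation}\label{eq:h}
g^*-\rho=dh+hd.
\end{equation}
The map $\rho$ kills the forms of type $(1,0)$ and $(1,1)$, so it preserves weights.

On $V$, we let these operators act in each variable, with the usual signs. We keep the notation $g^*,\rho$ for their products, and we put
\[
h=\sum_j\rho_1\cdots\rho_{j-1}\,h_j\,g_{j+1}^*\cdots g_i^*.
\]
Then \eqref{eq:h} still holds, and $\rho\cF\subset\cF$. For $x\in\Kh(V)$, set
\[
\Res x=g^*x-a(hR(x))\in\Kh(X\times\T^i).
\]
By \eqref{eq:h}, we have $R(\Res x)=\rho R(x)$ and $\Res a(\alpha)=a(\rho\alpha)$. So $\Res$ induces a map $\MK(V)\to\MK(X\times\T^i)$. This map is $\MK(X)$-linear and natural in $X$. It transforms restriction to $z_j=0$ into restriction to $s_j=0$.

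\subsection{Antiholomorphic superconnections on $V$}\label{ss:models}
Let $(\cA^\bullet,\db)$ be the sheaf of $(0,\bullet)$-forms on $V$. All $\cA^0$-modules are soft. An antiholomorphic superconnection is a $\Z$-graded smooth bundle $D$ of finite rank, with an operator $A''$ of degree $1$ on $\cA\otimes D$ that satisfies the Leibniz rule and $A''^2=0$. Its component of form degree $0$ is denoted by $v_0$.

We represent perfect complexes by bounded complexes $F$ of flat $\cO_V$-modules.

\begin{definition}
A \emph{model} of $F$ is an antiholomorphic superconnection $(D,A'')$ with an $\cA$-linear chain map $\phi:\cA\otimes D\to\cA\otimes_{\cO_V}F$, whose component $\phi_0:(D,v_0)\to\cA^0\otimes_{\cO_V}F$ is a quasi-isomorphism.
\end{definition}

The next result adapts \cite{Blo} and \cite[Theorem 6.7]{BSW} to $V$, where $\cA^k$ need not be flat over $\cA^0$.

\begin{proposition}\label{prop:model}
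Every perfect complex has a model. Pull-backs and tensor products of models are models. A morphism in the derived category lifts to a chain map between any two given models, and the cone of this chain map is a model of the cone.
\end{proposition}
\begin{proof}
Since $V$ is compact and $\cA^0$ is soft, there are a bounded complex of bundles $(D,v_0)$ and a quasi-isomorphism $\phi_0$ as above \cite[Proposition II.2.3.2]{SGA6}. Its cone $\mathcal C$ is a bounded exact complex of flat $\cA^0$-modules, so it stays exact after any extension of scalars. This proves the statement on pull-backs and tensor products. By softness, it also shows that for any bounded complex of bundles $D'$ and any $k$,
\begin{equation}\label{eq:exact}
\Gamma\bigl(V,\Hom(D',\cA^k\otimes\mathcal C)\bigr)\ \text{is exact}.
\end{equation}

Choose an operator $\delta$ of degree $1$ on $\cA\otimes\mathcal C$ that satisfies the Leibniz rule, extends the differential of $\cA\otimes F$, and has the cone differential as its term of form degree $0$. Then $\delta^2$ is $\cA$-linear and vanishes on $\cA\otimes F$. Let $k\ge1$ be the lowest form degree in $\delta^2$. As $[\delta,\delta^2]=0$, the term of form degree $k$ is a cocycle in the complex \eqref{eq:exact}, with $D'=D[1]$. So we can remove it by correcting $\delta$ in form degree $k$. After finitely many steps $\delta^2=0$, and the entries of $\delta$ give $A''$ and $\phi$.

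Now fix a model $E'$, and filter by the form degree. By \eqref{eq:exact}, the functor $\Gamma(V,\Hom_{\cA}(E',\cdot))$ turns $\phi$ into a quasi-isomorphism. For the same reason, it does so for the maps induced by quasi-isomorphisms of bounded flat complexes. Morphisms of the derived category therefore lift up to homotopy. The homotopy defines a map between the cones, whose term of form degree $0$ is a quasi-isomorphism by the five lemma.
\end{proof}

\subsection{The definition of $r$}\label{ss:class}
We grade the $D$-valued forms on $V$ by the degree in $D$ minus the weight, so that $A''$ has degree $1$. A superconnection $A$ on $D$ is called \emph{admissible} if all the components of $A-A''$ have degree $\le-1$. Admissible superconnections form an affine space. A Hermitian metric on $D$ provides one, namely $A''+A'$, where $A'$ is the adjoint of $A''$ \cite[Section 7]{BSW}. Its term of form degree $0$ is $v_0+v_0^*$.

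\begin{lemma}\label{lem:adm}
If $A_s$ is a path of admissible superconnections with the same $A''$, then $\ch(A_s)$ and $\CS(A_s)$ lie in $\cF$. If $A$ is admissible and $A_{[0]}$ is self-adjoint and invertible, then $\CS_\infty(A)\in\cF$ modulo exact forms.
\end{lemma}
\begin{proof}
Since $A''^2=0$, the operator $A_s^2$ has degree $\le0$, and $\dot A_s$ has degree $\le-1$. A supertrace only sees the components that preserve the degree in $D$, so the resulting forms have weight $\ge0$.

Let $\mathsf N$ be the number operator of $D$. The component of $A''$ of form degree $k$ has degree $1-k$ in $D$. Hence $T^{-\mathsf N/2}A_TT^{\mathsf N/2}$ is admissible for the same $A''$, which gives the second statement.
\end{proof}

\begin{proposition}\label{prop:gamma}
Let $(D,A'')$ be a model of $F$, and let $A$ be admissible. Then $\gamma(F)=[D,A]$ defines a ring homomorphism $\gamma:K_0(\Perf(V))\to\MK(V)$, which is natural in $X$ and commutes with restriction to faces.
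\end{proposition}
\begin{proof}
By Lemma \ref{lem:adm}, $[D,A]$ depends only on $(D,A'')$. It is additive on cones, because switching on the off-diagonal term of a cone is a triangular deformation. If $(D,v_0)$ is exact, then $v_0+v_0^*$ is invertible, so $[D,A]=0$ by \eqref{eq:van} and Lemma \ref{lem:adm}. By Proposition \ref{prop:model}, $\gamma(F)$ is therefore independent of the model, and additive on triangles. Finally, pull-backs and tensor products of admissible superconnections are admissible.
\end{proof}

\begin{definition}
For $\sigma\in K_i(X)$, put $r(\sigma)=\Res\gamma(\langle\sigma\rangle)$.
\end{definition}

The restriction of $e$ to the node lies in $K_{-1}(\mathrm{pt})=0$. Hence $r(\sigma)\in\MK^{-i}(X)$. Part (1) of Theorem \ref{thm:main} follows from the properties of $\langle\,\cdot\,\rangle$, $\gamma$ and $\Res$ established above.

\section{The theorem for embeddings}\label{sec:emb}

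In this Section, we prove \eqref{eq:main} for a holomorphic embedding $j:X\to Y$. The deformation to the normal cone is used as in \cite{Gil} and \cite[Section 9]{BSW}.

\begin{theorem}\label{thm:emb}
For $\sigma\in K_i(X)$, we have $r(j_!\sigma)=j_!r(\sigma)$.
\end{theorem}
\begin{proof}
Let $W$ be the blow-up of $Y\times\PP^1$ along $X\times\infty$, with projection $q:W\to Y$. The fibre of $W$ over $0$ is $Y$. The fibre over $\infty$ is the union of the blow-up $\widetilde Y$ of $Y$ along $X$ and of $\overline N=\PP(N_{X/Y}\oplus\C)$. Let $j_0,j_1,j_2$ be the embeddings of $Y,\overline N,\widetilde Y$ in $W$. Let $\pi:\overline N\to X$ be the projection. The zero section $\mathsf z:X\to\overline N$ is the transverse zero set of a section of the universal quotient bundle $Q$.

The manifold $X\times\PP^1$ embeds in $W$. It is transverse to $Y$ and to $\overline N$, and it does not meet $\widetilde Y$. Let $\tau\in K_i(W)$ be the direct image of the pull-back of $\sigma$ to $X\times\PP^1$. Base change, the projection formula and the Koszul resolution give
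\[
j_0^*\tau=j_!\sigma,\qquad j_1^*\tau=\mathsf z_!\sigma=\lambda(Q)\pi^*\sigma,\qquad j_2^*\tau=0.
\]
Since $\cO_W(Y)\simeq\cO_W(\overline N)\otimes\cO_W(\widetilde Y)$, we have
\[
1-\cO_W(-Y)=\bigl(1-\cO_W(-\overline N)\bigr)+\cO_W(-\overline N)\bigl(1-\cO_W(-\widetilde Y)\bigr).
\]
Multiply this identity by $r(\tau)$, and apply Proposition \ref{prop:zero} to the three divisors, then to $\mathsf z$. By part (1) of Theorem \ref{thm:main}, we obtain
\[
j_{0!}\,r(j_!\sigma)=j_{1!}\bigl(\lambda(Q)\pi^*r(\sigma)\bigr)=j_{1!}\,\mathsf z_!\,r(\sigma).
\]
It remains to apply $q_!$, since $qj_0=\mathrm{id}$ and $qj_1\mathsf z=j$.
\end{proof}

\section{Dirac superconnections with closed torsion}\label{sec:fam}

Here $X$ is a compact complex manifold, but the base $Z$ and the bundles on $X\times Z$ are only smooth. Subsection \ref{ss:loc} proves a local index theorem. Subsection \ref{ss:ind} defines an analytic index in $\Kh(Z)$, and Subsection \ref{ss:rig} compares it with integration.

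\subsection{The local index theorem}\label{ss:loc}
Fix a Hermitian metric on $X$ with K\"ahler form $\omega$. We follow the conventions of \cite[Subsections 4.5 and 10.3--10.6]{BSW}. The quantization map $c$ makes a form of type $(k,l)$ act on $\Lambda(\overline{T^*X})$ with degree $l-k$. If $\mathsf D$ is the spin$^c$ Dirac operator of the Levi-Civita connection, then
\[
\db+\db^*=\mathsf D+c(\beta),\qquad\beta=\tfrac{\sqrt{-1}}2(\db-\partial)\omega.
\]
In general $\beta$ is not closed. We use instead the closed form
\begin{equation}\label{eq:H}
H=\beta+\sqrt{-1}\,\partial\omega=\tfrac{\sqrt{-1}}2\,d\omega.
\end{equation}
The added operator $c(\sqrt{-1}\,\partial\omega)$ has degree $-1$.

Let $E$ be a $\Z_2$-graded bundle on $X\times Z$ with a superconnection $A=\nabla+\Phi$, where $\nabla$ is a connection. Let $\cH$ be the bundle over $Z$ with fibres $\Omega^{0,\bullet}(X,E)$. Let $c_t$ and $\mathsf D_t$ be associated with $\omega/t$, the Dirac operator being twisted by $\nabla$. If $\nabla^Z$ is the part of $\nabla$ along $Z$, we define a superconnection on $\cH$ by
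\[
\bA_t=\nabla^Z+\mathsf D_t+c_t(H/t+\Phi).
\]

\begin{proposition}\label{prop:loc}
There is a closed form $\cT\in\cF$ on $X$, which represents the Todd class and depends only on $\omega$, such that
\[
\lim_{t\to0}\ch(\bA_t)=\int_X\cT\ch(A).
\]
As $t\to0$, the form $\ch(\bA_t)$ and the integrand of $\CS(\bA_t)$ have asymptotic expansions in powers of $t^{1/2}$, which can be differentiated along $Z$.
\end{proposition}
\begin{proof}
After conjugation by $t^{\mathsf N/2}$, where $\mathsf N$ is the number operator of $\Lambda(\overline{T^*X})$, we have $\mathsf D_t=\sqrt t\,\mathsf D$, and $c_t=t^{k/2}c$ on $k$-forms. The Lichnerowicz formula of \cite{Bis} and \cite[Theorem 10.12]{BSW} is an algebraic identity, valid for any odd form $\Psi=H/t+\Phi$. Let $(w_a)$ be an orthonormal frame for $\omega$, and let $\nabla^H=\nabla^{\mathrm{LC}}+c(i_{\cdot}H)$, twisted by $\nabla$. The formula reads
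\begin{multline*}
\bA_t^2=-\frac t2\bigl(\nabla^H_{w_a}+c_t(i_{w_a}\Phi)\bigr)^2+\frac t8K^X+c_t\Bigl(A^2+\frac12\Tr R^{TX}+\frac{dH}t\Bigr)\\
+\sum_{k\ge2}\epsilon_kt^k\sum_{a_1<\dots<a_k}c_t\bigl((i_{w_{a_1}}\cdots i_{w_{a_k}}\Psi)^2\bigr).
\end{multline*}
Here $K^X$ is the scalar curvature, $R^{TX}$ is the Chern curvature, and the $\epsilon_k$ are universal constants. In coordinates dilated by $\sqrt t$, the coefficients are smooth in $\sqrt t$. The expansions therefore follow from the theory of generalized Laplacians \cite[Chapter 2]{BGV}, which does not require self-adjointness.

Trivialize by parallel transport with respect to $\nabla^H$, and apply Getzler's rescaling as in the proof of \cite[Theorem 12.1]{BSW}. Then $c_t(\alpha)$ tends to exterior multiplication by $\alpha$. The term $dH/t$ is zero. The term $c_t(i_{w_a}\Phi)$ carries a factor $\sqrt t$, so it disappears in the limit. In the last sum, only the terms $(i_{w_a}i_{w_b}H)^2$ could survive, and they are squares of scalar $1$-forms, hence zero. The limit operator on $T_{\R,x}X$ is thus
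\[
-\frac12\Bigl(\partial_{w_a}+\frac12\langle R'y,w_a\rangle\Bigr)^2+A^2+\frac12\Tr R^{TX},
\]
where $R'$ is the matrix of $2$-forms obtained from the curvature of $\nabla^H$ by exchanging its two pairs of indices.

Since $dH=0$, \cite[Theorem 1.6]{Bis} identifies $R'$ with the curvature of the connection on $T_{\C}X$ that has the opposite torsion. This identity is polynomial in $H$, so it holds for our imaginary $H$. Mehler's formula now gives the limit, with $\cT=\widehat A(R')\,e^{c_1(TX,\omega)/2}$. This is a Chern-Weil form for the Todd class.

Finally, the connection $\nabla^{\mathrm{LC}}+c(i_\cdot\beta)$ preserves the degree \cite[Subsection 10.4]{BSW}, and $c(i_\cdot\partial\omega)$ has components of degree $0$ and $-2$. So the entries of $R'$ have types $(1,1)$ and $(2,0)$, and $\cT\in\cF$.
\end{proof}

Let $\CS_0$ be the constant term in the expansion of $\CS\bigl((\bA_u)_{t\le u\le1}\bigr)$ in powers of $t^{1/2}$ and $\log t$. By Proposition \ref{prop:loc},
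\[
d\CS_0=\ch(\bA_1)-\int_X\cT\ch(A).
\]

\subsection{The analytic index}\label{ss:ind}
A \emph{taming} of $(E,A)$ consists of a graded bundle $U$ of finite rank on $Z$ with a superconnection $A^U$, and of a superconnection $\bB$ on $\cH\oplus U$, subject to two conditions.
\begin{itemize}
\item The coefficients of $\bB-(\bA_1\oplus A^U)$ are sums of bundle endomorphisms and of smoothing operators.
\item The operator $\bB_{[0]}$ is invertible, and it is self-adjoint for some Hermitian metrics on $E$ and $U$.
\end{itemize}
The Chern-Simons forms of Subsection \ref{ss:Kh}, including $\CS_\infty(\bB)$, are defined for such superconnections and have the same properties \cite[Chapter 9]{BGV}. Put
\begin{align*}
\kappa&=-\CS_0-\CS(\bA_1\oplus A^U,\bB)-\CS_\infty(\bB),\\
\ind(E,A)&=-[U,A^U]+a(\kappa).
\end{align*}
Then
\begin{equation}\label{eq:kappa}
d\kappa=\int_X\cT\ch(A)+\ch(A^U).
\end{equation}

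\begin{proposition}\label{prop:ind}
Tamings exist, and $\ind(E,A)$ does not depend on the taming. It defines a $\Kh(Z)$-linear map $\ind:\Kh(X\times Z)\to\Kh(Z)$, natural in $Z$, such that
\[
R(\ind x)=\int_X\cT R(x),\qquad\ind a(\alpha)=a\Bigl(\int_X\cT\alpha\Bigr).
\]
\end{proposition}
\begin{proof}
Suppose that $\bB$ satisfies all the conditions, except that $\bB_{[0]}$ is only known to be invertible near a closed subset $Z_0$, possibly empty. Put $\cH'=\cH\oplus U$. Choose $n$ smooth sections of $\cH'^-$ that vanish near $Z_0$, and that together with $\bB_{[0]}$ define a surjection $\cH'^+\oplus\C^n\to\cH'^-$. Let $U'$ be its kernel. Adding the orthogonal projection on $U'$, we get an isomorphism
\[
\cH'^+\oplus\C^n\to\cH'^-\oplus U'.
\]
With its adjoint, it gives a taming. Near $Z_0$, this taming is the sum of $\bB$ and of a summand of finite rank whose term of form degree $0$ is invertible. By \eqref{eq:van}, such a summand does not change $\ind(E,A)$. The case $Z_0=\emptyset$ proves existence.

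Given two tamings, the two bundles $U$ have the same class in $KU^0(Z)$, namely minus the index of the family. After adding invertible summands, we may assume that they are isomorphic. Interpolate linearly over $Z\times[0,1]$, take the self-adjoint part in form degree $0$, and apply the above with $Z_0=Z\times\{0,1\}$. By \eqref{eq:kappa}, the curvature of the resulting class is pulled back from $Z$. So \eqref{eq:hom} shows that the two indices agree.

Tamings can be pulled back, added, and tensored with a bundle with connection on $Z$. The last operation multiplies $\kappa$ by the Chern character form of that bundle. Finally, by \eqref{eq:hom} and \eqref{eq:kappa}, changing $A$ along a path changes $\ind(E,A)$ by $a(\int_X\cT\CS(A_s))$. These facts give the remaining statements.
\end{proof}

\subsection{Comparison with integration}\label{ss:rig}
Choose an odd form $\theta$ on $X$ such that $d\theta=\cT-\Td(X)$. If $Z$ is closed, stably complex and of odd dimension, let $q_!:KU^0(X\times Z)\to KU^{-1}(X)$ be the topological Gysin map.

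\begin{proposition}\label{prop:rig}
There is a homomorphism $\mu:KU^{-1}(X)\to\C/\Z$ such that for every such $Z$ and every $x\in\Kh(X\times Z)$,
\[
\int^K_Z\ind x-\int^K_{X\times Z}x=\int_{X\times Z}\theta\,\Td(Z)R(x)+\mu(q_!x).
\]
\end{proposition}
\begin{proof}
Let $I(Z,x)$ be the left-hand side minus the integral containing $\theta$. By Proposition \ref{prop:ind} and Stokes' formula, $I(Z,x)$ vanishes if $x=a(\alpha)$, and also if $Z$ bounds a manifold over which $x$ extends. So it is an additive bordism invariant of $Z$ and of the topological class of $x$.

Let $Z'\subset Z$ be the transverse zero set of a section of a bundle $Q$. Apply Lemma \ref{lem:zero} on $Z$ and on $X\times Z$, and use the linearity and naturality of $\ind$. We get
\[
I(Z,\lambda(Q)x)-I(Z',x)=\int_{X\times Z}(d\theta\,\psi-\theta\,d\psi)\Td(Z)\Td(Q)^{-1}R(x)=0.
\]

We now argue as for Baum-Douglas cycles. Embed $Z$ in a sphere $S^m$, with $m$ odd and large, with complex normal bundle $\nu$. Let $x'$ be the product of $x$ and of the Thom class of $\nu$. It is supported in the interior of $X\times B$, where $B$ is the disc bundle of $\nu$. The preceding identity, applied to the zero section of $\PP(\nu\oplus\C)$, gives
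\[
I(Z,x)=I(\PP(\nu\oplus\C),x').
\]
Glue the cylinders over $\PP(\nu\oplus\C)$ and $S^m$ along $B\times1$. The result is a bordism between these two manifolds, with a third boundary component on which $x'$ vanishes. Hence $I(Z,x)=I(S^m,x')$.

The classes that come from $X$ extend over the ball. So $I(S^m,\cdot)$ factors through the Gysin map to $KU^{-1}(X)$, which sends $x'$ to $q_!x$. The same argument, applied to $S^m\subset S^{m+2}$, shows that the resulting homomorphism $\mu$ does not depend on $m$.
\end{proof}

\section{The theorem for projections}\label{sec:proj}

Let $X,S$ be compact complex manifolds, and let $p:X\times S\to S$ be the projection. In Subsection \ref{ss:dir}, we show that $\ind$ computes the direct image of higher $K$-classes. In Subsection \ref{ss:diag}, we identify $\ind$ with the Gysin map, and we deduce \eqref{eq:main}.

\subsection{The direct image over $S\times C^i$}\label{ss:dir}
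Since $\cT\in\cF$, Proposition \ref{prop:ind} shows that $\ind$ induces a map from $\MK(X\times S\times\T^i)$ to $\MK(S\times\T^i)$.

\begin{theorem}\label{thm:dir}
For $\sigma\in K_i(X\times S)$, we have $r(p_!\sigma)=\ind r(\sigma)$.
\end{theorem}
\begin{proof}
Represent $\langle\sigma\rangle$ by a perfect complex $F$ on $X\times S\times C^i$. The projection to $S\times C^i$, still denoted by $p$, is proper and smooth. By Grauert's theorem, $G=Rp_*F$ is perfect, and its formation commutes with base change \cite[Chapter III]{BS}. It represents $\langle p_!\sigma\rangle$.

Choose models $(D,A'')$ of $F$ and $(\underline D,\underline A'')$ of $G$, with Hermitian metrics. Let $A,\underline A$ be the associated admissible superconnections, and put $x=[D,A]$ and $\underline x=[\underline D,\underline A]$.

Let $\cH$ be the bundle with fibres $\Omega^{0,\bullet}(X,D)$. As in \cite[Subsection 10.2]{BSW}, we view $A''$ as an antiholomorphic superconnection on $\cH$. By Proposition \ref{prop:model}, the counit $Lp^*G\to F$ lifts to a chain map of models. This is a chain map $\phi$ from $\underline D$ to $\cH$, whose coefficients are smoothing operators. At each point of $S\times C^i$, its component $\phi_0$ of form degree $0$ on the base represents the base change morphism. So the fibrewise cone of $\phi_0$ is exact.

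We work on the complex manifold $S\times(\PP^1)^i$. All the forms below commute with restriction to faces, so they are forms on $S\times C^i$. By \cite[Theorem 10.12]{BSW} and \eqref{eq:H},
\[
\bA_t=A''+A'_t+c_t(\sqrt{-1}\,\partial\omega/t),
\]
where $A'_t$ is the adjoint of $A''$ on $\cH$ for the metric $\omega/t$. So $\bA_t$ is admissible for the total grading of $\cH$. Lemma \ref{lem:adm} holds in this setting, with the same proof, because the total degree takes only finitely many values. Therefore $\CS_0\in\cF$.

Let $U=\underline D[1]$, with the superconnection $A^U$ induced by $\underline A$, and set
\[
\bB=(\bA_1\oplus A^U)+\phi+\phi_0^*-c(\sqrt{-1}\,\partial\omega).
\]
Then $\bB_{[0]}$ is the sum of the differential of the fibrewise cone and of its adjoint. By Hodge theory it is invertible, so $\bB$ is a taming.

To go from $\bA_1\oplus A^U$ to $\bB$, first switch on $\phi$. This deformation is triangular, so its Chern-Simons form vanishes. Then switch on the last two terms. Along this second path, the superconnection is admissible for the cone of $\phi$. By Lemma \ref{lem:adm}, we may therefore take $\kappa\in\cF$.

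Pull this taming back by $g$. By \eqref{eq:kappa} and Proposition \ref{prop:ind}, we find that
\[
\ind(g^*x)=g^*\underline x+a(g^*\kappa),\qquad d\kappa=\int_X\cT R(x)-R(\underline x).
\]
The operator $h$ acts only on the variables of $C^i$, so it commutes with $\int_X\cT$. Using \eqref{eq:h}, we get
\[
\ind(\Res x)=g^*\underline x+a\bigl(g^*\kappa-hR(\underline x)-hd\kappa\bigr)=\Res\underline x+a(\rho\kappa).
\]
As $\rho\kappa\in\cF$, the theorem follows.
\end{proof}

\subsection{The diagonal}\label{ss:diag}

\begin{proposition}\label{prop:diag}
There is an odd current $\eta_X\in\cF'$ on $X$ such that for all $Z$ and $x$ as in Proposition \ref{prop:rig},
\[
\int^K_Z\ind x-\int^K_{X\times Z}x=\int_{X\times Z}\eta_X\Td(Z)R(x).
\]
\end{proposition}
\begin{proof}
Take $S=X$ and $i=0$. Let $q:X\times S\to X$ be the first projection, let $\Delta$ be the diagonal embedding, and let $x_\Delta\in\Kh(X\times S)$ represent $r(\Delta_!\cO_X)$.

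By Theorem \ref{thm:dir}, $\ind x_\Delta=1+a(\kappa)$, with $\kappa\in\cF$. By Theorem \ref{thm:emb}, equation \eqref{eq:gys} holds for $f=\Delta$, $x=1$, $y=x_\Delta$, and some $\eta_1\in\cF'$. Put $\eta_2=q^*\Td(X)^{-1}\eta_1$. By \eqref{eq:curv},
\[
p^*\Td(S)\,R(x_\Delta)=\delta_\Delta+d\eta_2.
\]

Let $\xi\in\Kh(S\times\T)$. We apply Proposition \ref{prop:rig} with $Z=S\times\T$ and $x=x_\Delta\,p^*\xi$. The left-hand side is
\[
\int_{S\times\T}\bigl(\kappa\Td(S)-p_*\eta_1\bigr)R(\xi).
\]
By Stokes' formula, the integral containing $\theta$ is
\[
\int_{S\times\T}\bigl(\theta+p_*(q^*d\theta\wedge\eta_2)\bigr)R(\xi).
\]
By Atiyah-Hirzebruch \cite{AH}, the topological class of $x_\Delta$ is the Gysin image of $1$ under $\Delta$. So $q_!x$ is the class $[\xi]\in KU^{-1}(X)$ obtained by integrating $\xi$ along $\T$. Set
\[
\eta_X=\kappa\Td(S)-p_*\eta_1-p_*(q^*d\theta\wedge\eta_2).
\]
Since $d\theta=\cT-\Td(X)$ lies in $\cF$, we have $\eta_X\in\cF'$. We have shown that
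\[
\mu([\xi])=\int_{X\times\T}(\eta_X-\theta)R(\xi).
\]
Taking $\xi=a(\alpha)$, we see that $\eta_X-\theta$ is closed. Every class in $KU^{-1}(X)$ is of the form $[\xi]$. So for arbitrary $Z$ and $x$, the differentiable Riemann-Roch formula gives
\[
\mu(q_!x)=\int_X(\eta_X-\theta)\ch(q_!x)=\int_{X\times Z}(\eta_X-\theta)\Td(Z)R(x).
\]
We conclude by inserting this into Proposition \ref{prop:rig}.
\end{proof}

\begin{proof}[Proof of part (3) of Theorem \ref{thm:main}]
Let $x$ represent a class in $\MK(X\times S\times\T^i)$, and put $Z=(S\times\T^i)^\natural$. For $\xi\in\Kh(Z)$, apply Proposition \ref{prop:diag} to $x\,p^*\xi$. Since $\ind$ is $\Kh(Z)$-linear, we obtain \eqref{eq:gys}, with
\[
y=\ind x,\qquad\eta=p_*\bigl(\eta_X\Td(S)R(x)\bigr)\in\cF'.
\]
Thus $\ind x=p_!x$. By Theorem \ref{thm:dir}, equation \eqref{eq:main} holds for projections. Any $f$ is the composition of its graph embedding $X\to X\times Y$ and of a projection. Theorem \ref{thm:emb} and the functoriality of both direct images give the general case.
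\end{proof}

\section{Integral Deligne cohomology}\label{sec:int}

It remains to pass from $\MK$ to Deligne cohomology. In Subsection \ref{ss:newton}, we define the classes $\mathfrak s_k$ and prove part (2) of Theorem \ref{thm:main}. Subsection \ref{ss:adams} lifts differential characters to differential $K$-theory, and Subsection \ref{ss:end} proves Theorem \ref{thm:int}.

\subsection{Newton classes}\label{ss:newton}
Let $\Hh^n(Z)$ be the group of differential characters with values in $\C/\Z$ and curvature of degree $n$ \cite{ChS}. We also write $R$ and $a$ for its structure maps. The $k$-th Newton polynomial defines an additive map $\widehat{\mathfrak s}_k:\Kh(Z)\to\Hh^{2k}(Z)$. On bundles with connection it is the Cheeger-Simons class, and it sends $a(\alpha)$ to $a(k!\,\alpha_{2k-1})$. On a stably complex manifold $M$, formula \eqref{eq:Theta} then defines $\widehat\Theta_p(x)\in\Hh^{2p}(M)$. Its curvature is the component of degree $2p$ of $m_p\Td(M)R(x)$.

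Let $P=X\times\T^i$, and pull the Deligne complex $\Z(p)$ back from $X$ to $P$. Its cohomology in degree $2p$ is
\[
H^{2p}_{\mathcal D}(P,\Z(p))=\{u\in\Hh^{2p}(P):R(u)\in F^p\}\,/\,a(F^p).
\]
This description is compatible with products and with the Chern classes of holomorphic bundles \cite{Hao}. So $\widehat{\mathfrak s}_k$ descends to $\MK(P)$, and we set
\[
\mathfrak s_k(\sigma)=\int_{\T^i}\widehat{\mathfrak s}_k(r(\sigma))\in H^{2k-i}_{\mathcal D}(X,\Z(k)).
\]
We regard $\varepsilon$ also as the generator of $H^1(C,\Z)$, and we orient $\T^i$ so that integration is left inverse to multiplication by $g^*\varepsilon^{\times i}$.

\begin{proof}[Proof of part (2) of Theorem \ref{thm:main}]
Let $\sigma$ come from the $K$-theory of holomorphic vector bundles on $X$. Since $C^i$ is projective, the product $\langle\sigma\rangle$ can be formed in the exact categories of vector bundles. It is then the class of a virtual vector bundle on $X\times C^i$.

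By the choice of $e$, the image of $\langle\sigma\rangle$ in $\pi_0\operatorname{holim}K(X\times C_\bullet^i)$ is $\sigma\times\varepsilon^{\times i}$. The regulator $\ch^{\mathrm G}$ of \cite{Gil} is induced by a map of simplicial presheaves, so it commutes with homotopy limits. Hence, in the rational Deligne cohomology of $X\times C^i_\bullet$,
\[
\ch^{\mathrm G}\langle\sigma\rangle=\ch^{\mathrm G}(\sigma)\times\varepsilon^{\times i}.
\]
The filtered de Rham cohomology of $X\times C^i_\bullet$ is computed by our forms on $X\times C^i$, because restriction to faces is surjective. Also, on vector bundles, $\ch^{\mathrm G}$ is the Cheeger-Simons class of a compatible connection. So the left-hand side is the Chern character of $\gamma(\langle\sigma\rangle)$.

The triple $(g^*,\rho,h)$ defines a residue map in Deligne cohomology, which commutes with the Chern character. It is linear over the classes of $X$, and it is $g^*$ on $H^*(C^i,\Z)$. Applying it and integrating over $\T^i$, we get $\ch(\sigma)=\ch^{\mathrm G}(\sigma)$.
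\end{proof}

\subsection{A lifting lemma}\label{ss:adams}

\begin{lemma}\label{lem:adams}
Let $b\ge-1$ and $k\ge0$, with $n=b+k\ge0$. Let $Z$ be a compact manifold of dimension $\le2n+1$, and let $y\in\Hh^{2b+2}(Z)$. There is a class $\xi\in\Kh(Z)$, with $R(\xi)=m_kR(y)$, that has the following property. If $M$ is a closed stably complex manifold of dimension $2l+1\le2n+1$ with a smooth map to $Z$, and if $x\in\Kh(M)$, then
\begin{equation}\label{eq:adams}
\int^K_Mx\,\xi=\frac{m_k}{m_{l-b}}\int_M\widehat\Theta_{l-b}(x)\,y.
\end{equation}
The right-hand side is $0$ if $l<b$.
\end{lemma}
\begin{proof}
If $b=-1$, then $y$ is a locally constant integer. We take $\xi=m_ky$, and compute both sides on a manifold bounded by $M$.

Assume that $b\ge0$. Let $L$ be a compact manifold with boundary that has the homotopy type of a finite $(2n+2)$-skeleton of $K(\Z,2b+2)$. Its odd rational homology vanishes. Up to a term $a(\alpha)$, the class $y$ is pulled back from $L$. Adding $a(\alpha)$ to $y$ and $a(m_k\alpha)$ to $\xi$ preserves \eqref{eq:adams}. So it is enough to construct $\xi$ on $L$.

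By Adams \cite{Ada}, there is a map of spectra $\mathbf a:ku\to\Sigma^{2k}H\Z$ that is rationally $m_k\ch_k$. Let $G$ be $\Q$ or $\Q/\Z$. For dimension reasons, $ku_{2n+2}(L;G)\to KU_0(L;G)$ is bijective. So $z\mapsto\langle y,\mathbf az\rangle$ defines two compatible homomorphisms $KU_0(L;G)\to G$. By the universal coefficient theorem for $KU$ \cite{Yos}, they are the pairings with a class in $KU^0(L)$. Its Chern character is the class of $m_ky$. Let $\xi$ be a differential refinement with curvature $m_kR(y)$.

The two sides of \eqref{eq:adams} have the same variation under bordism. So their difference is a homomorphism on the torsion group $MU_{2l+1}(L\times\Z\times BU)$. Suppose that $\nu$ copies of $M$, with their data, bound $W$. We view $W$ as a closed $\Z/\nu$-manifold. Each side of \eqref{eq:adams} is then of the form
\[
\frac1\nu\Bigl(m_k\int_W\Td(W)R(x)R(y)-w\Bigr),
\]
where $w\in\Z/\nu$ is the corresponding topological characteristic number of $W$ \cite{FM,ChS}. For the right-hand side,
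\[
w=\frac{m_k}{m_{l-b}}\bigl\langle\Theta_{l-b}(x)\,y,[W]\bigr\rangle.
\]
For the left-hand side, $w=\langle\xi,z\rangle=\langle y,\mathbf az\rangle$. Here $z\in ku_{2n+2}(L;\Z/\nu)$ is the image of $x\cap[W]$, multiplied by the $(n-l)$-th power of the Bott element.

To compare these two numbers, consider the composition
\[
\Sigma^{2(n-l)}MU\wedge(\Z\times BU)_+\to ku\xrightarrow{\ \mathbf a\ }\Sigma^{2k}H\Z.
\]
Rationally, it is the product of the Thom class and of $(m_k/m_{l-b})\Theta_{l-b}$. Its source has torsion-free cohomology, so this also holds integrally. The two values of $w$ therefore agree.
\end{proof}

\subsection{A proof of Theorem \ref{thm:int}}\label{ss:end}
Put $P=Y\times\T^i$. A class in $H^{2p}_{\mathcal D}(P,\Z(p))$ is represented by a pair $(\mathfrak c,\zeta)$, where $\mathfrak c$ is a smooth integral cycle and $\zeta$ is a current such that $\delta_{\mathfrak c}+d\zeta\in F^p$. The pairs $(\partial\mathfrak b,-\delta_{\mathfrak b})$ are trivial, and so are the pairs $(0,\zeta)$ with $\zeta$ exact or in $F^p$. The Gysin map is the direct image of both entries.

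Such a pair defines a function on the differential characters $y$ of degree $\dim\mathfrak c+1$,
\begin{equation}\label{eq:char}
y\mapsto y(\mathfrak c)+\int_P\zeta\,R(y).
\end{equation}
If the pair represents $u\in\Hh^{2p}(P)$, this function is $y\mapsto\int_Pu\,y$ \cite{HLZ}.

Suppose that \eqref{eq:char} equals $\int_P\eta'R(y)$ for a current $\eta'\in F^p$. We claim that the class of $(\mathfrak c,\zeta)$ vanishes. Testing on flat $y$, we find that $\mathfrak c=\partial\mathfrak b$. The current $\delta_{\mathfrak b}+\zeta-\eta'$ then pairs integrally with all closed forms that have integral periods. So it is the sum of an integral cycle and of an exact current, which proves the claim.

Write $2l_X+1$ and $2l_Y+1$ for the dimensions of $(X\times\T^i)^\natural$ and $P^\natural$. Put $b=l_Y-p$, so that $l_X-b=p+d$ and $b+k=\max(l_X,l_Y)$. If $b<-1$, the group in \eqref{eq:int} is zero.

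Otherwise, let $y\in\Hh^{2b+2}(P^\natural)$, and let $\xi$ be given by Lemma \ref{lem:adams}. By Theorem \ref{thm:main}, equation \eqref{eq:gys} holds for representatives $x_X,x_Y$ of $r(\sigma),r(f_!\sigma)$, with a current $\eta\in\cF'$ that does not depend on $\xi$. Applying \eqref{eq:adams} to both integrals, we obtain
\[
\frac{m_k}{m_p}\int_{P^\natural}\widehat\Theta_p(x_Y)\,y-\frac{m_k}{m_{p+d}}\int_{(X\times\T^i)^\natural}\widehat\Theta_{p+d}(x_X)\,f^*y=m_k\int\eta\,R(y).
\]
If $i$ is even, we take for $y$ the product of a character on $P$ and of the tautological character of degree $1$ on the extra circle. Only the component of $\eta$ of degree $2p-1$ contributes, and it lies in $F^p$. By the claim,
\[
\frac{m_k}{m_p}\,\widehat\Theta_p(x_Y)=\frac{m_k}{m_{p+d}}\,f_*\widehat\Theta_{p+d}(x_X)\quad\text{in }H^{2p}_{\mathcal D}(P,\Z(p)).
\]
Integration over $\T^i$ gives \eqref{eq:int}. Dividing by $m_k$, we get the rational formula. \qed

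\end{document}
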